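# From time reversal to large deviations for ASEP and nonattractive lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full large deviation principle in Euler scaling for one-dimensional nearest neighbor lattice gases with positive local jump rates, Bernoulli invariant measures and strictly convex or concave flux. The initial data are deterministic and arbitrary. The rate function is the one proposed by Jensen and Varadhan: the total positive entropy production of a weak solution. We use no attractiveness, integrability or added viscosity.

The main step is the lower bound. Time reversal shows that *some* configuration sustains a nonentropic shock at the predicted cost. We transfer this to *every* configuration with the same profile by gluing two independent processes along weak shocks. For step initial data, we obtain an explicit tail for the current, and hence the decay rates of its exponential moments.

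## 1. Introduction

Driven lattice gases are basic models of transport out of equilibrium, and their integrated currents are basic models of growing interfaces. For the asymmetric simple exclusion process (ASEP) with right and left rates $p<q$, Borodin, Corwin and Sasamoto [BCS] used duality to write the moments $\mathbb E[(p/q)^{kN_x(t)}]$ as contour integrals. Here $N_x(t)$ counts the particles at or to the left of $x$. For large $t$, such a moment is carried by rare histories in which the current falls short by an amount proportional to $t$. The formulas require special rates and special initial data. One would like to know what these histories are, what they cost, and whether the answer depends on solvability.

Jensen [J] and Varadhan [Va] proposed an answer for the totally asymmetric process (TASEP). The histories are weak solutions of the hydrodynamic equation, and their cost is the entropy they produce with the wrong sign. This article proves that description for a class of systems which in general have neither exact formulas nor a monotone coupling.

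Fix a local function $c:\{0,1\}^{\mathbb Z}\to[0,1]$. Let $\sigma_x$ be the shift, set $c_x=\sigma_xc$, and let $\eta^x$ be $\eta$ with $\eta_x$ and $\eta_{x+1}$ exchanged. On the ring $\mathbb Z/N\mathbb Z$, the lattice gas jumps from $\eta$ to $\eta^x$ at rate $c_x(\eta)$. Let $\nu_\rho$ be the Bernoulli product measure, and write $\hat\varphi(\rho)=\nu_\rho(\varphi)$. We assume:

- **(A1)** $c(\eta)>0$ if and only if $\eta_0\ne\eta_1$.
- **(A2)** $c(\eta^0)-c(\eta)=\sigma_1G-G$ for some local function $G$.
- **(A3)** The flux $f=\hat j$, where $j=c\cdot(\eta_0-\eta_1)$, is strictly convex on $[0,1]$.

Condition (A2) expresses the invariance of the measures $\nu_\rho$. A concave flux is reduced to (A3) by reflection.

ASEP with $0<p<q$ is an example. Up to the unit of time, the assumptions survive if we add to both rates any nonnegative local function of the sites other than $0,1$. They also survive if we multiply $q$ by $1+\beta(1-\eta_{-1}-\eta_2)$ with $\beta$ small. Such systems are generally not attractive.

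The height function satisfies $h(x)-h(x-1)=\eta_x$, and an exchange at $x$ adds $\eta_{x+1}-\eta_x$ to $h$ on $x+N\mathbb Z$. Put $h^N(t,x)=N^{-1}h_{Nt}(Nx)$, interpolated linearly in $x$. We use the supremum norm on $[0,T]\times[0,1]$.

A *profile* is a Lipschitz function on $\mathbb R$ whose derivative is 1-periodic with values in $[0,1]$. A *weak solution* is a Lipschitz function $h(t,x)$ with $\partial_xh\in[0,1]$ and $\partial_th+f(\partial_xh)=0$ almost everywhere. Its *entropy production* is the distribution
$$\Pi_h=\partial_ts(\partial_xh)+\partial_x\psi(\partial_xh),\qquad s(\rho)=\rho\log(2\rho)+(1-\rho)\log(2-2\rho),\quad \psi'=s'f'.$$
Fix a profile $h_0$. For a profile-valued weak solution with $h(0)=h_0$, set
$$I(h)=\sup\big\{\langle\Pi_h,\varphi\rangle:\ \varphi\in C_c^\infty((0,T)\times\mathbb R/\mathbb Z),\ 0\le\varphi\le1\big\}.$$
For all other paths set $I(h)=\infty$. When $I(h)<\infty$, $\Pi_h$ is a Radon measure and $I(h)$ is the mass of its positive part $\Pi_h^+$.

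**Theorem 1.1.** *Assume (A1)–(A3). Take any deterministic initial data with $h^N(0)\to h_0$. Then $I$ has compact level sets, and for every measurable set $\mathcal A$ of paths,*
$$-\inf_{\mathcal A^\circ}I\le\liminf_{N\to\infty}\frac1N\log\mathbb P(h^N\in\mathcal A)\le\limsup_{N\to\infty}\frac1N\log\mathbb P(h^N\in\mathcal A)\le-\inf_{\overline{\mathcal A}}I .$$

For step initial data the one-point variational problem can be solved. Define
$$f^*(v)=\max_{0\le\rho\le1}(\rho v-f(\rho)),\qquad \kappa(v,m)=\int_0^1\frac{(\rho v-f(\rho)-m)_+}{\rho(1-\rho)}\,d\rho .$$
The function $\kappa$ is convex, and nonincreasing in $m$. It is finite exactly when $m\ge v_+$, and zero exactly when $m\ge f^*(v)$.

**Corollary 1.2.** *Run the lattice gas on $\mathbb Z$ from $\eta_x=\mathbf 1_{x\ge1}$. For $f'(0)<v<f'(1)$, $v_+<m<f^*(v)$ and $\lambda>0$,*
$$\lim_{t\to\infty}\frac1t\log\mathbb P\big(N_{\lfloor vt\rfloor}(t)\le mt\big)=-\kappa(v,m),\qquad \lim_{t\to\infty}\frac1t\log\mathbb E\big[e^{-\lambda N_{\lfloor vt\rfloor}(t)}\big]=-\min_{m'}\big(\lambda m'+\kappa(v,m')\big).$$

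Thus the decay rates of the moments in [BCS] depend on the dynamics only through $f$. For ASEP and $v=0$, the corollary recovers a theorem of Das and Zhu [DZ], which was derived from a Fredholm determinant.

For TASEP, Jensen and Varadhan proved the upper bound, and the lower bound at special solutions. Vilensky [Vi] enlarged that class. Quastel and Tsai [QT] obtained the full principle for TASEP from its exact transition probabilities. Their rate function is the relaxation of $I$ along a class of elementary solutions. For viscous and stochastic conservation laws, see [BBMN, M]. The approximation of a general weak solution at the right cost is singled out in [BBMN] as an open problem. We carry out the approximation needed here in Section 5 and the Appendix.

Theorem 1.1 contains the hydrodynamic limit beyond shocks. Rezakhanlou [R] proved that limit for attractive systems. Without attractiveness, Yau's method [Y] applies until the first shock, and the compensated compactness method of Fritz and Tóth [FT] requires speeding up the symmetric part of the dynamics.

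Our upper bound starts from the microscopic entropy balance used in [J, K, Va]. We prove it with a power saving error, uniformly in the initial configuration. It can therefore be applied in boxes of all mesoscopic sizes, and the errors can be summed over scales. This gives the compactness needed in Tartar's div-curl argument [T].

The lower bound presents a different obstacle. A nonentropic shock, or *antishock*, is the time reversal of an ordinary shock. This identifies its cost, but only from an unknown and possibly rare set of initial configurations. Without a monotone coupling, one cannot compare these with a given configuration. Nor can one simply rearrange one configuration into another: heights that differ by $o(N)$ may be far more than $N$ exchanges apart.

We instead run the given process and a slightly stronger antishock independently, and join them where their heights cross. A signed count of the crossings shows that, after a local resampling, the junction is distributed as a mixture of product shock measures. For ASEP and special pairs of densities, such measures evolve exactly [BS]. We show that for every lattice gas in our class they can be maintained at a cost which vanishes with the strength of the shock.

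The gluing uses jumps in both directions and product invariant measures. In particular, Theorem 1.1 does not cover TASEP or $q$-TASEP.

### 1.1. Outline

Section 2 proves the local entropy inequality. Section 3 deduces the upper bound. Section 4 contains the gluing theorem. Section 5 proves the lower bound and Corollary 1.2. The Appendix constructs backward characteristics for weak solutions of finite cost.

### 1.2. Notations

The functions $c$ and $G$ depend on the sites in $[-R,R]$. Bond $x$ joins $x$ to $x+1$, and $\nabla_xF$ is the change of $F$ under the exchange at $x$. Constants $C$ may change from line to line. Fix $V>\max|f'|$, and put
$$\mathcal V=[f'(0),f'(1)],\qquad \mathcal L(t,x)=\max_{0\le\rho\le1}(\rho x-tf(\rho)),\qquad S_tg(x)=\min_y\big(g(y)+\mathcal L(t,x-y)\big).$$
For a profile $g$, the minimum in the Hopf–Lax semigroup $S_t$ is attained with $x-y\in t\mathcal V$. By mollification and Jensen's inequality, every weak solution on a convex domain satisfies
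$$h(t',x')-h(t,x)\le\mathcal L(t'-t,x'-x),\qquad t\le t'. \tag{1.1}$$
A segment with speed in $\mathcal V$ is *calibrated* if (1.1) is an equality at its endpoints.

## 2. Conditioned dynamics and a local entropy inequality

### 2.1. Conditionings

Give each bond a rate one Poisson clock with independent uniform marks in $[0,1]$. A ring at $x$ causes an exchange if its mark is at most $c_x$. Fix the initial state. Let $E$ be an event determined by the clocks up to time $TN$, with $\mathbb P(E)\ge e^{-MN}$, and let $\mathbb Q=\mathbb P(\cdot\mid E)$. Constants in this section may depend on $M$ and $T$, but not on $E$ or the initial state.

Let $\lambda_x(t,y)$ be the $\mathbb Q$-intensity of rings at $x$ with mark $y$. With $\mathcal H(\lambda)=\lambda\log\lambda-\lambda+1$, put
$$\tilde c_x=\int_0^{c_x}\lambda_x\,dy,\qquad k_x(t)=\mathbb E_{\mathbb Q}\int_0^1\mathcal H(\lambda_x)\,dy,\qquad e_x(t)=\mathbb E_{\mathbb Q}|\tilde c_x-c_x|.$$
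For every real $\Theta$, convex duality gives
$$\tilde c_x\Theta\le c_x(e^\Theta-1)+\int_0^1\mathcal H(\lambda_x)\,dy. \tag{2.1}$$
By Girsanov's formula, the *cost measure*
$$\mathsf k_N=\frac1N\sum_x\int_0^{TN}k_x(t)\,\delta_{(t/N,x/N)}\,dt$$
has mass $-N^{-1}\log\mathbb P(E)$.

The *average* of a quantity means its average over $x$ and $t\le TN$. The average of $k_x$ is $O(N^{-1})$. Since $e_x\le C(\sqrt{k_x}+k_x)$, the average of $e_x$ is $O(N^{-1/2})$.

**Definition 2.1.** A *conditioning with limit $h$* is a sequence of such events $E_N$, with $M$ fixed, for which $\sup_{E_N}\|h^N-h\|\to0$. Subsequences are allowed.

Let $\mathcal K$ be the compact set of profile-valued paths from $h_0$ which are 1-Lipschitz in time. The number of rings in a macroscopic rectangle is Poisson with mean of order $N^2$. Since heights are 1-Lipschitz in space, it follows that
$$\mathbb P\big(\operatorname{dist}(h^N,\mathcal K)>\varepsilon\big)\le e^{-c(\varepsilon)N^2} \tag{2.2}$$
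for large $N$. Taking a point in the support of a limit law of $h^N$ under $\mathbb Q$ gives the following.

**Lemma 2.2.** *If $\mathbb P(E_N)\ge e^{-MN}$, then along a subsequence there is a conditioning $E_N'\subset E_N$, with limit in $\mathcal K$, such that $\mathbb P(E_N')\ge e^{-o(N)}\mathbb P(E_N)$.*

### 2.2. Local equilibrium

Let $\mu_t$ be the $\mathbb Q$-law of the height function at time $t$, taken modulo $N^2$. For an interval $J$, obtain $\mu_t^J$ by permuting the occupation variables in $J$ uniformly at random. Put $\alpha_J(t)=\|\mu_t-\mu_t^J\|_1$.

**Lemma 2.3.** *The average of $\alpha_J$ over time and over the translates of $J$ is at most $C|J|^2N^{-1/2}$. The same holds for the average over a partition of a macroscopic arc into translates of $J$.*

*Proof.* We use the standard Feynman–Kac bound; see [KL, Appendix 1]. There are $2^NN^2$ states, and counting measure is invariant by (A2). Let $L^s$ be the symmetric part of the generator. Set $\phi_t=(\mu_t+\varepsilon)^{1/2}$ and $U_t=-L^s\phi_t/\phi_t$.

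The top eigenvalue of $L^s+U_t$ is zero. Hence $\mathbb E\exp\int U_t\,dt\le(2^NN^2)^{1/2}$, and the entropy inequality gives $\int\mu_t(U_t)\,dt\le CN$. Letting $\varepsilon\to0$ yields
$$\int_0^{TN}\langle\sqrt{\mu_t},-L^s\sqrt{\mu_t}\rangle\,dt\le CN.$$
By (A1) and the Cauchy–Schwarz inequality, $\|\nabla_x\mu_t\|_1$ has average $O(N^{-1/2})$. Finally, every permutation of $J$ is a product of adjacent transpositions in which each is used at most $|J|$ times. ∎

Take $\ell\le N^{1/10}$ large. Let $u_x$ be the density of $\eta$ on $[x-\ell,x+\ell]$, and set $\beta_x=\alpha_{[x-\ell,x+\ell]}+\ell^{-1/2}$. The average of $\beta_x$ is $O(\ell^{-1/2})$.

Under the symmetrized law, the window is a sample without replacement given $u_x$. Therefore, for local $\varphi$, bounded $\chi$ and $|y-x|\le2R$,
$$\mathbb E_{\mathbb Q}\Big|\frac1\ell\sum_{|z-x|\le\ell/2}\sigma_z\varphi-\hat\varphi(u_x)\Big|\le C\beta_x,\qquad \big|\mathbb E_{\mathbb Q}\big[(\sigma_y\varphi-\hat\varphi(u_x))\chi(u_x)\big]\big|\le C\beta_x\|\chi\|_\infty. \tag{2.3}$$

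We also need to predict a site from the sites on one side of it. For $\ell\le x-a\le 2N/3$, let $p_x=\mu_t(\eta_x=1\mid\eta_a,\dots,\eta_{x-1})$. Then
$$\mathbb E_{\mathbb Q}|p_x-u_x|\le C\beta_x. \tag{2.4}$$
To see this, let $u^-$ and $u^+$ be the densities on the $\ell$ sites before and after $x$. Exchanging $x$ with each of the later sites shows that $p_x$ is within $C\beta_x$ of the conditional expectation of $u^+$, in $L^1$. Both $u^\pm$ are within $C\beta_x$ of $u_x$ in $L^1$, and $u^-$ is known under the conditioning. This proves (2.4).

### 2.3. The entropy inequality

Put $u^N(t,x)=u_{\lfloor Nx\rfloor}(Nt)$, $A(\rho)=(s(\rho),\psi(\rho))$ and $B(\rho)=(\rho,f(\rho))$. Divergences are taken in $(t,x)$.

**Proposition 2.4.** *Let $\varphi(t,x)=\chi(t)\omega(x)$ with $\chi,\omega$ smooth and nonnegative. Suppose $\chi(0)=\chi(T)=0$, and $\omega$ is unimodal with support of length at most $1/2$. Then*
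$$\mathbb E_{\mathbb Q}\langle\operatorname{div}A(u^N),\varphi\rangle\le\int\varphi\,d\mathsf k_N+C_\varphi\ell^{-1/4}.$$

*Proof.* Multiply (A2) by $\sum_yy(\eta_y-\rho)$ and integrate against $\nu_\rho$. This gives $f=\rho(1-\rho)\hat G'$. Hence we may take $\psi=fs'-\hat G$.

We may assume $\mu_t>0$, by mixing in a small multiple of the stationary process and removing it at the end. Let $J=[a,b]$ with $4\ell\le|J|\le 2N/3$. Let $F_t$ be the density of the law of $\eta|_J$ relative to the uniform measure, and let $H_J=\mu_t(\log F_t)$.

The chain rule for entropy gives $H_J=\sum_{x\in J}\mu_t(s(p_x))$. Since $s$ is Hölder continuous of order $1/2$, (2.4) yields
$$\Big|H_J-\sum_{x\in J}\mu_t(s(u_x))\Big|\le C\ell+C\sum_{x\in J}\beta_x^{1/2}. \tag{2.5}$$
Next, $dH_J/dt=\sum_{x=a-1}^b\mathbb E_{\mathbb Q}[\tilde c_x\Theta_x]$ with $\Theta_x=\nabla_x\log F_t$. There are three kinds of bonds.

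(1) If $a+R\le x\le b-R$, then $c_x$ depends only on $\eta|_J$. By (2.1) and a change of variables, the term is at most $\mu_t(c_x(\eta^x)-c_x(\eta))+k_x$. By (A2) and (2.3), these expectations sum to $\mu_t(\hat G(u_b)-\hat G(u_a))+O(\beta_a+\beta_b)$.

(2) Each of the remaining bonds inside $J$ contributes at most $\mu_t|e^{\Theta_x}-1|+k_x\le C(\beta_a+\beta_b)+k_x$.

(3) An exchange at $b$ flips $\eta_b$. So we may take $\Theta_b=(1-2\eta_b)s'(p_b)$, which satisfies $\mu_t(e^{\Theta_b})=1$. Let $\bar s'$ be $s'$ truncated at $\pm Y$, where $e^Y=\ell^{1/4}$. By (2.1), $\mathbb E_{\mathbb Q}[\tilde c_b(\Theta_b-Y)_+]\le e^{-Y}+k_b$. Hence
$$\mathbb E_{\mathbb Q}[\tilde c_b\Theta_b]\le-\mu_t\big(\sigma_bj\cdot\bar s'(p_b)\big)+Ye_b+e^{-Y}+k_b .$$
The function $\bar s'$ has Lipschitz constant at most $4e^Y$. Also $|f\cdot(s'-\bar s')|\le Ce^{-Y}$, because $f(0)=f(1)=0$. By (2.3) and (2.4), the first term on the right is $-\mu_t((fs')(u_b))+O(\ell^{1/4}\beta_b)$. The bond $a-1$ is symmetric, with the opposite sign.

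Altogether,
$$\frac{dH_J}{dt}\le\sum_{x\in J}k_x+\mu_t\big(\psi(u_a)-\psi(u_b)\big)+\mathrm{err}_a+\mathrm{err}_b, \tag{2.6}$$
where $\mathrm{err}_x\ge0$ does not depend on $J$ and has average $O(\ell^{-1/4})$.

Apply this to $J=\{x:\omega(x/N)>y\}$ and integrate over $y$. The levels with $|J|<4\ell$ have measure $O(\ell/N)$ and may be omitted. A site $x$ is the right endpoint for a set of levels of measure $(\omega(x/N)-\omega((x+1)/N))_+\le C/N$, and similarly on the left. Now multiply by $N^{-1}\chi(t/N)$, integrate by parts in $t$, and use (2.5). ∎

## 3. From the entropy inequality to the upper bound

From now on $\ell=\lfloor N^{1/100}\rfloor$.

**Proposition 3.1.** *Consider a conditioning with limit $h$. Then $\mathbb E_{\mathbb Q}\|u^N-\partial_xh\|_{L^1}\to0$, and $h$ is a weak solution. Moreover, $\Pi_h\le\mathsf k$ for every weak limit $\mathsf k$ of the cost measures.*

Before proving this, we record a quantitative div-curl lemma. The use of increments is in the spirit of [GP]. Define
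$$\begin{aligned}D(\rho,\rho')&=(\rho-\rho')(\psi(\rho)-\psi(\rho'))-(f(\rho)-f(\rho'))(s(\rho)-s(\rho'))\\&=\frac12\int_{\rho'}^{\rho}\!\int_{\rho'}^{\rho}(s'(y)-s'(y'))(f'(y)-f'(y'))\,dy\,dy'.\end{aligned}$$
This function is continuous, and by (A3) it is positive off the diagonal.

Fix an even, smooth, unimodal probability density $\omega$ on $[-\frac12,\frac12]$. Put $\phi(t,x)=\omega(t)\omega(x)$ and $\phi_r=r^{-2}\phi(\cdot/r)$.

**Lemma 3.2.** *Let $O'\Subset O\subset\mathbb R^2$ be open, let $0\le\chi\in C_c^\infty(O')$, and let $u:O\to[0,1]$ be measurable. Put*
$$a(r)=\|(\phi_r*\operatorname{div}A(u))_+\|_{L^1(O')}+\|\phi_r*\operatorname{div}B(u)\|_{L^1(O')}.$$
*For small $z\in\mathbb R^2$ and small $r_0<r_1$,*
$$\int\chi^2D(u(\cdot+z),u)\le\frac{C|z|}{r_1}+C\Big(\sum_{r=2^kr_0\le r_1}r(1+a(r))\Big)^{1/2}+C\sum_F\|F-\phi_{r_0}*F\|_2,$$
*where $k\ge0$ and $F$ ranges over $F_1=\chi A(u)$ and $F_2=\chi B(u)$.*

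*Proof.* Integration by parts shows that $\int\chi\,\phi_r*\operatorname{div}A(u)$ is bounded. The commutator of $\chi$ with $\phi_r*\operatorname{div}$ is bounded on bounded fields. Thus $\|\phi_r*\operatorname{div}F\|_1\le C(1+a(r))$. Also $\|\phi_r*\operatorname{div}F\|_\infty\le C/r$. Since $|\hat\phi|\ge1/2$ on the unit disc, Plancherel's theorem gives
$$\int_{1/(2r)\le|\xi|\le1/r}|\xi|^{-2}|\xi\cdot\hat F|^2\,d\xi\le Cr(1+a(r)).$$
The same integral over $|\xi|\ge1/r_0$ is at most $C\|F-\phi_{r_0}*F\|_2^2$.

Up to $O(|z|)$, the left side of the lemma is the integral of the determinant of the increments of $F_2$ and $F_1$. Apply Plancherel's theorem to it. Frequencies below $1/r_1$ contribute at most $C|z|/r_1$. For the others, use
$$|\xi|\,\big|\det(\hat F_2,\overline{\hat F_1})\big|\le|\xi\cdot\hat F_1||\hat F_2|+|\xi\cdot\hat F_2||\hat F_1|$$
and the Cauchy–Schwarz inequality. ∎

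*Proof of Proposition 3.1.* Fix $O'\Subset(0,T)\times\mathbb R$ and put $r_0=\ell^{10}/N$. We first show that $u=u^N$ satisfies
$$\mathbb E_{\mathbb Q}\,a(r)\le C(1+\ell^{-1/4}/r) \tag{3.1}$$
for all small $r=2^kr_0$. Write $L=rN$.

*Step 1: one box.* Let $X(z)=Nr^2(\phi_r*\operatorname{div}A(u^N))(z)$. It depends on the process in a microscopic box of duration $L$ and width at most $2L$. It satisfies $|X|\le C_0L$.

Consider the same functional $X'$ on a ring of $\Lambda L$ sites, with $\Lambda$ a large constant, started from any configuration. Apply Proposition 2.4 on that ring to the event $\{X'>y\}$. Either this event has probability less than $e^{-L}$, or
$$y\le-\|\phi\|_\infty\log\mathbb P(X'>y)+CL\ell^{-1/4}.$$
Consequently $\mathbb E e^{\gamma X'_+}\le e^{CL\ell^{-1/4}}$ for some constant $\gamma\in(0,1)$.

*Step 2: all boxes.* Build the small ring from the $\Lambda L$ sites around the box, with their clocks and their configuration at the bottom of the box. Then $X=X'$ unless a chronological chain of rings, with steps of length at most $2R$, joins the ends of this interval to the box. For large $\Lambda$, counting chains bounds the probability of this event by $e^{-C_0L}$.

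Given the past, $X_+$ is thus dominated by a function of these clocks alone, with the exponential moment of Step 1. Take $O(r^{-2})$ boxes on a lattice, with their enlargements disjoint. The Markov property, independence of the clocks and the entropy inequality give
$$\mathbb E_{\mathbb Q}\sum X_+\le C(N+r^{-2}L\ell^{-1/4}).$$
Averaging over translations of the lattice proves (3.1) for the field $A$.

*Step 3: the conservation law.* Under $\mathbb Q$,
$$dh(x)=-\sigma_xj\,dt+(\eta_{x+1}-\eta_x)(\tilde c_x-c_x)\,dt+dM_x,$$
where the $M_x$ are orthogonal martingales with brackets $\int\tilde c_x\,dt$. Average this against a smooth kernel $\tilde\phi_r$ of scale $r$. In $L^1(\mathbb Q\times O')$, the last two terms contribute $O(N^{-1/2})$ and $O(1/L)$. By (2.3), replacing $\sigma_xj$ by $f(u_x)$ costs $O(\ell/L+\ell^{-1/2})$.

Hence $\tilde\phi_r*(\partial_th^N+f(u^N))=O(\ell^{-1/2})$ in this norm. Clearly $\tilde\phi_r*(\partial_xh^N-u^N)=O(\ell/L)$. Taking $\tilde\phi=\partial_x\phi$ and $\tilde\phi=\partial_t\phi$, respectively, completes (3.1).

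*Step 4: compactness.* Let $u'_x$ be the density on $[x-\ell^{11},x+\ell^{11}]$. By Lemma 2.3, the average of $\mathbb E_{\mathbb Q}|u_x-u_x'|$ tends to zero. A microscopic space-time shift of size $\ell^{10}$ changes $u'_x$ by $O(1/\ell)$ on average, because $u_x'$ is a normalized difference of two heights. So the last term in Lemma 3.2 tends to zero in mean.

By (3.1), the sum over scales has mean at most $C(r_1+\ell^{-1/4}\log N)$. Letting $N\to\infty$, then $|z|\to0$, then $r_1\to0$, we obtain
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\sup_{|z|\le\varepsilon}\mathbb E_{\mathbb Q}\int\chi^2|u^N(\cdot+z)-u^N|=0 .$$
For fixed $r$, $\phi_r*u^N\to\phi_r*\partial_xh$. Therefore $u^N\to\partial_xh$ strongly. Step 3 shows that $h$ is a weak solution. Proposition 2.4 gives $\phi_r*\Pi_h\le\phi_r*\mathsf k$, and we let $r\to0$. ∎

Part (b) of the next lemma is Panov's single entropy theorem [P]. Since $s$ is not Lipschitz, we include the proof, following De Lellis, Otto and Westdickenberg [DOW].

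**Lemma 3.3.** *(a) Let weak solutions $h_n$ converge locally uniformly to $h$, with $\Pi_{h_n}^+$ locally uniformly bounded in mass. Then $h$ is a weak solution and $\Pi_{h_n}\to\Pi_h$ as distributions.*

*(b) Let $h$ be a weak solution on the triangle $\{t-r\le t'\le t,\ |x'-x|\le V(t-t')\}$, with $\Pi_h\le0$ in its interior. Then a calibrated segment joins $(t,x)$ to the base.*

*Proof.* (a) Here $a(r)$ is bounded uniformly in $n$. Lemma 3.2 with $r_0\to0$ shows that $\partial_xh_n$ is precompact in $L^1_{\rm loc}$.

(b) By convexity of $f$, $h$ is a viscosity subsolution. Suppose $h-\varphi$ has a strict local minimum, equal to zero, at an interior point $z$, with $\varphi\in C^1$. The function $(\delta+\varphi-h)_+$, restricted to a neighborhood of $z$, is Lipschitz with compact support. Let $\pi$ be a limit, as $\delta\to0$, of the distribution of $\partial_xh$ on the set where this function is positive.

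Its gradient integrates to zero, so $\partial_x\varphi(z)=\pi(\rho)$ and $\partial_t\varphi(z)=-\pi(f)$. Using it as a test function in $\Pi_h\le0$ gives
$$0\le\operatorname{Cov}_\pi(s,f)-\operatorname{Cov}_\pi(\psi,\rho)=-\tfrac12\iint D\,d\pi\,d\pi .$$
Thus $\pi$ is a point mass, and $\partial_t\varphi+f(\partial_x\varphi)=0$ at $z$. So $h$ is a viscosity solution. By uniqueness in the cone of dependence [CL], it is given by the Hopf–Lax formula. ∎

*Proof of Theorem 1.1: upper bound.* The level sets of $I$ lie in $\mathcal K$ and are closed by Lemma 3.3(a). By (2.2), it suffices to prove the local bound at each $h\in\mathcal K$. Suppose that
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty} N^{-1}\log\mathbb P(\|h^N-h\|<\varepsilon)=-M>-\infty.$$
A diagonal argument gives a conditioning with limit $h$ whose cost measures have mass at most $M+o(1)$. Proposition 3.1 gives $I(h)\le M$. ∎

By Lemma 3.3(b), $I$ can vanish only at $h(t)=S_th_0$. This gives the hydrodynamic limit.

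**Corollary 3.4.** *If $h^N(0)\to h_0$, then $h^N$ converges in probability to $(S_th_0)_{t\le T}$.*

## 4. Gluing along weak shocks

**Definition 4.1.** For profiles $g,g'$, let $\mathcal C_\tau(g,g')$ be the smallest $M\in[0,\infty]$ such that
$$\liminf_{N\to\infty}N^{-1}\log\mathbb P\big(\|h^N(\tau)-g'\|<\varepsilon\big)\ge-M$$
for every $\varepsilon>0$ and *every* sequence of initial data with $h^N(0)\to g$.

This cost is lower semicontinuous in $g'$. By a diagonal argument, the bound holds with an arbitrarily small loss, uniformly over initial data in a small neighborhood of $g$. The Markov property then shows that the cost of passing near finitely many profiles in succession is at most the sum of the individual costs.

For $v_+<m<f^*(v)$, the equation $\rho v-f(\rho)=m$ has two roots $0<a<b<1$. The corresponding antishock is
$$W_{a,b}(t,x)=\max\big(ax-tf(a),\,bx-tf(b)\big).$$
Its entropy production lies on the line $x=vt$. Integration by parts shows that its density in time is
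$$\psi(b)-\psi(a)-v(s(b)-s(a))=\int_a^bs''(\rho)(\rho v-f(\rho)-m)\,d\rho=\kappa(v,m). \tag{4.1}$$
We also use
$$w_{v,m}(t,x)=\min_{0\le t'\le t}\big(mt'+\mathcal L(t-t',x-vt')\big)=\max_{\rho\in[0,1]\setminus(a,b)}(\rho x-tf(\rho)). \tag{4.2}$$
The second equality is the minimax theorem. Thus $w_{v,m}=W_{a,b}$ in the fan $f'(a)t\le x\le f'(b)t$, and $w_{v,m}=\mathcal L$ outside it.

Given finitely many points $x_i$ and pairs $(v_i,m_i)$, define the *elementary step*
$$\mathcal E_tg=\min\Big(S_tg,\ \min_i\big[g(x_i)+w_{v_i,m_i}(t,\cdot-x_i)\big]\Big).$$
Here and below, minima over points include their integer translates.

**Theorem 4.2.** *There is $c_f>0$, depending only on $f$, with the following property. Let $r\le1/4$, and let the intervals $[x_i-r,x_i+r]$ be disjoint modulo 1. Suppose that $g=g(x_i)+W_{a_i,b_i}(0,\cdot-x_i)$ on the $i$th interval. Then for $\tau\le c_fr$,*
$$\mathcal C_\tau(g,\mathcal E_\tau g)\le\tau\sum_i\kappa(v_i,m_i).$$

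The proof occupies the rest of this section. We take $c_f$ so small that $\tau\le1/10$ and $V\tau\le r/4$.

### 4.1. An antishock from some initial configuration

**Lemma 4.3.** *Let $a,b$ correspond to $(v,m)$, and let $c_f$ be small enough. There are initial data and a conditioning $E_N$ on $[0,\tau]$, defined for all large $N$, whose limit equals $W_{a,b}$ on $|x|\le1/8$ and which satisfies $\mathbb P(E_N)\ge e^{-N\tau\kappa(v,m)-o(N)}$.*

*Proof.* Take the density $a$ on $[-\frac14,0)$, $b$ on $[0,\frac14]$, and affine from $b$ to $a$ on $[\frac14,\frac34]$. Let the jump travel at speed $v$, and solve by characteristics elsewhere. For a time depending only on $f$, the density remains Lipschitz away from the jump. Call the height $\bar h$, with $\bar h(0,0)=0$, and put $\Sigma(t)=\int_0^1s(\partial_x\bar h(t,x))\,dx$. By (4.1), $\Sigma(\tau)-\Sigma(0)=\tau\kappa(v,m)$.

Let $\mathcal A_t$ be the set of configurations whose height is within $\varepsilon_N$ of $\bar h(t)$, up to a constant. If $\varepsilon_N\to0$ slowly, Stirling's formula shows that $\mathcal A_t$ has uniform measure $e^{-N\Sigma(t)+o(N)}$.

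The uniform measure is stationary, and the reversed process has rates $c(\eta^0)$. After a reflection of space, it satisfies (A1)–(A3) with the same $f$. The weak solution $-\bar h(\tau-t,-x)$ has nonpositive entropy production. By Lemma 3.3(b) and Corollary 3.4, the reversed process follows it from every point of $\mathcal A_\tau$, with probability tending to one.

Hence the stationary forward process follows $\bar h$, up to a constant and an error $o(1)$, with probability at least $e^{-N\Sigma(\tau)-o(N)}$. On this event it starts in a set of measure at most $e^{-N\Sigma(0)+o(N)}$. Some configuration in that set has the required property. ∎

### 4.2. Product shock measures

Let $\rho^+>\rho^-$ and $\Delta=\rho^+-\rho^-$. Let $\nu^X$ be the product measure with density $\rho^+$ at sites $x\le X$ and $\rho^-$ at sites $x>X$. Define
$$\zeta_X(\eta)=\hat G(\rho^+)-\hat G(\rho^-)-c_X(\eta^X)\Big(\frac{\nu^X(\eta^X)}{\nu^X(\eta)}-1\Big).$$
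For $x_1\le X<x_2$, (A2) gives
$$\nu^X\Big[\sum_{x=x_1}^{x_2-1}c_x\nabla_xF\Big]=\nu^X\Big[\big(\sigma_{x_2}G-\sigma_{x_1}G+\hat G(\rho^+)-\hat G(\rho^-)-\zeta_X\big)F\Big]. \tag{4.3}$$
Taking $F=1$ and $x_1,x_2$ far from $X$ shows that $\nu^X(\zeta_X)=0$.

The next lemma says that the defect $\zeta_X$ can be removed by moving $X$ and changing the rates slightly.

**Lemma 4.4.** *Let $\rho^-$ range over a compact subset of $(0,1)$, and let $\varepsilon'>0$. For all sufficiently small $\Delta>0$, there are local functions $J$ and $\varphi_x$, with range and size bounded independently of $\rho^\pm$, such that for all bounded $F$,*
$$\nu^0[\zeta_0F]=\sum_x\nu^0[\varphi_x\nabla_xF]+\nu^1[(\sigma_1J)F]-\nu^0[JF]. \tag{4.4}$$
*The sum is over a fixed finite set, and $\sum_x\|\varphi_x\|_\infty^2\le\varepsilon'$.*

*Proof.* Let $\mathsf B$ be an interval containing $0$ and $1$. Adjacent exchanges connect all configurations in $\mathsf B$ with the same particle number. So a signed measure on $\{0,1\}^{\mathsf B}$ with zero mass at each particle number is a *divergence*: it acts as $F\mapsto\sum_x\nu^0[\varphi_x\nabla_xF]$. The $\varphi_x$ are bounded by $C_{\mathsf B}$ times its norm.

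*Step 1.* Let $\zeta$ be any function on $\{0,1\}^{\mathsf B}$ with $\nu^0(\zeta)=0$. Let $P(z)=\nu^0[\zeta z^{\sum_{\mathsf B}\eta}]$, so that $P(1)=0$. Let $\mathsf B'$ be $\mathsf B$ without its last site. Choose a function $J$ of $\sum_{\mathsf B'}\eta$ such that
$$\nu^0\big[Jz^{\sum_{\mathsf B'}\eta}\big]=\frac{P(z)}{\Delta(z-1)}.$$
On $\mathsf B$, the generating function of $(\sigma_1J)\nu^1$ is this polynomial times $1+\rho^+(z-1)$. That of $J\nu^0$ is this polynomial times $1+\rho^-(z-1)$. Their difference is $P$. So $\zeta$ has a representation of the form (4.4), with $J$ and $\varphi_x$ bounded by $C_{\mathsf B}(\|\zeta\|_\infty+\|P\|/\Delta)$.

*Step 2.* Write $\rho=\rho^-$ and $\chi=\rho(1-\rho)$. We have $\zeta_0=\Delta\zeta^\circ+O(\Delta^2)$, where $\zeta^\circ$ is local and $\nu_\rho(\zeta^\circ)=0$. Choose a local function $J^\circ$ of positive sites with
$$\nu_y(\zeta^\circ)=(y-\rho)\nu_y(J^\circ)/\chi\qquad\text{for all }y.$$
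Put $J'=n^{-1}\sum_{k=1}^n\sigma_kJ^\circ$ and $\zeta'=(\sigma_1J')(\eta_1-\rho)/\chi$. Since $d\nu^1/d\nu^0=1+\Delta(\eta_1-\rho)/\chi$,
$$\zeta_0\nu^0=\big[(\sigma_1J')\nu^1-J'\nu^0\big]-(\sigma_1J'-J')\nu^0+(\zeta_0-\Delta\zeta')\nu^0 .$$

The first term has the required form. The second is an average of $n$ translates of a fixed divergence, all in the region where $\nu^0$ is homogeneous. It gives functions $\varphi_x$ of size $C/n$ on $n+C$ bonds.

The third term has mean zero and size $O(\Delta)$. Since $\nu_y(\zeta^\circ-\zeta')=0$ for all $y$, its polynomial $P$ is $O_n(\Delta^2)$. Step 1 gives functions $\varphi_x$ of size $O_n(\Delta)$.

In total $\sum\|\varphi_x\|_\infty^2\le C/n+C_n\Delta^2$. Choose $n$ large and then $\Delta$ small. ∎

### 4.3. The gluing kernel

We describe the construction for one antishock $(a,b)$ at $x_1=0$, with $g(0)=0$. For several, use an independent copy of the construction in each interval. All estimates below are local, and they add.

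Fix a small $\varepsilon'>0$. We then choose $\varepsilon$ small, then $\delta$ small, and finally let $N\to\infty$. Put $a'=a-\varepsilon$ and $b'=b+\varepsilon$, and let $\kappa'$ be the value of (4.1) for this pair. Take the following independent objects.

- The process $h^1$, started from the given initial data. We condition it on an event of probability $1-o(1)$ on which its rescaling is within $o(1)$ of $S_tg$.
- The conditioned process of Lemma 4.3 for $(a',b')$.
- An integer $n$ uniform in $[\delta N,2\delta N]$. Let $h^2$ be the preceding process plus $n$.
- A threshold $\theta$ uniform in $[\varepsilon/200,\varepsilon/100]$.

On $|x|\le r/2$, the function $d_\infty=S_tg-W_{a',b'}$ is homogeneous of degree one in $(t,x)$. It is negative for $|x|>Vt$. In the fan of $(a,b)$ it is at least $c_\varepsilon t$. Outside the fan, the two slopes are $(a,a')$ on the left and $(b,b')$ on the right. Hence the set
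$$\mathcal Z=\{(t,x):\ t\le\tau,\ |x|\le r/2,\ \delta/2\le d_\infty\le3\delta\}$$
satisfies
$$|\mathcal Z\cap\text{fan}|\le C_\varepsilon\delta^2,\qquad|\mathcal Z\setminus\text{fan}|\le C\delta/\varepsilon. \tag{4.5}$$

In the zone $|x|\le rN/2$, the heights $h^1$ and $h^2$ can be within $o(N)$ of each other only in $N\mathcal Z$. Let $h^\circ=\min(h^1,h^2)$ in this zone, and $h^\circ=h^1$ on the rest of the ring. This is a height function, and it equals $h^1$ at time zero. We now resample it near the crossings.

Let $K=\lfloor N^{1/50000}\rfloor$, $K_2=K^{20}$ and $K_3=K^{1000}$. Divide the zone into *blocks* of $K_3$ sites. A block is *on* if the densities of $(h^1,h^2)$ in it are both within $\theta$ of $(a,a')$, or both within $\theta$ of $(b,b')$.

In such a block, rename the two processes $h^\pm$ so that their block densities satisfy $\rho^+>\rho^-$. Then $\Delta\in[0.98\varepsilon,1.02\varepsilon]$. Let $\bar\rho$ be $a-\varepsilon/2$ or $b+\varepsilon/2$, according to the case. For $y\in K\mathbb Z$, define:

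- the window $I_y=(y-5K,y+5K]$;
- the density $D_y$ of a configuration on $(y-10K,y+10K]$, and the set $A_y=\{D_{y-K}\ge\bar\rho>D_y\}$;
- the kernel $\mathcal T_y$, which resamples the configuration in $I_y$ from $\sum_{X\in I_y}\nu^X$ conditioned on its particle number in $I_y$.

Note that $\mathcal T_y$ preserves $A_y$. Call $y$ *active* if all of the following hold:

1. $[y-30K,y+30K]$ lies in a block which is on;
2. $|h^1(y)-h^2(y)|\le10K$;
3. $h^\circ\in A_y$, and $h^\circ\notin A_{y'}$ for the other grid points with $|y'-y|\le10K$.

Active windows are disjoint. Let $\mathcal G=\mathcal G(h^1,h^2;\cdot)$ be the law of $h^\circ$ after applying $\mathcal T_y$ at every active $y$.

A quantity is *negligible* if it decays faster than every power of $N$. A pair $\eta^\pm$ is *typical* on an interval if every subinterval $J$ satisfies
$$\Big|\sum_{x\in J}\eta_x^\pm-\rho^\pm|J|\Big|\le\max(|J|,K)^{3/5}.$$
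By Hoeffding's inequality, atypical pairs have negligible probability under $\nu_{\rho^+}\otimes\nu_{\rho^-}$, and also after symmetrization in a block. All our uses of typicality remain valid after a bounded number of changes to the pair.

Let $U=(x_L,x_R]$ be an interval of $K_2$ sites. Let $x^*$ be the point where the line of slope $\rho^+$ through $(x_L,h^+(x_L))$ meets the line of slope $\rho^-$ through $(x_R,h^-(x_R))$. Call $x^*$ *central* if it lies in $U$ at distance at least $K_2^{3/4}$ from both ends.

**Lemma 4.5.** *Fix $h^+(x_L)$ and $h^-(x_R)$ with $x^*$ central, and put $n_U=h^-(x_R)-h^+(x_L)$. Let $\eta^\pm$ have law $\nu_{\rho^+}\otimes\nu_{\rho^-}$ on $U$. Up to a negligible error in total variation, the glued configuration on $U$ has law*
$$\Xi=\Delta\sum_{X\in U}\nu^X\Big(\,\cdot\ ;\ \sum_U\eta=n_U\Big).$$

*Proof.* We use a discrete form of the signed Kac–Rice formula. Let $\xi_X=h^-(X)-h^+(X-1)$. Let $\omega^X$ be the configuration equal to $\eta^+$ before $X$, to $\xi_X$ at $X$, and to $\eta^-$ after $X$. Put $\pi(1)=\rho^+$, $\pi(0)=1-\rho^+$, and $\pi=0$ otherwise. Consider the signed measure
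$$\mathcal S=\sum_{X\in U}(\eta^+_X-\eta^-_X)\,\pi(\xi_X)\,\delta_{\omega^X}.$$
The pair $(\eta_X^+,\eta_X^-)$ is independent of $\omega^X$. Therefore $\mathbb E\,\mathcal S=\Xi$ exactly.

Let $d=h^+-h^-$. The terms with $\xi_X=0$ count the steps of $d$ between $0$ and $1$, with their signs. The terms with $\xi_X=1$ count the steps between $-1$ and $0$. For a typical pair $d(x_L)<0<d(x_R)$, so $\mathcal S$ has total mass $\pi(0)+\pi(1)=1$.

For a typical pair, all sites with $|d|\le1$ lie within $C_\varepsilon K^{3/5}$ of one site $X_0$, and $|X_0-x^*|\le K_2^{2/3}$. Outside this small interval, each $\omega^X$ charged by $\mathcal S$ has the same heights as $h^\circ$. For all these configurations,
$$D_y=\rho^-+\Delta\min\Big(1,\Big(\frac12+\frac{X_0-y}{20K}\Big)_+\Big)+o(1). \tag{4.6}$$
So they all belong to exactly one set $A_y$, the same for each, and $|y-X_0|\le2K$. This $y$ is active.

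Let $\mathcal T$ act on measures by restricting to $A_y$, applying $\mathcal T_y$, and summing over $y$. We have shown that $\mathcal G=\mathcal T\mathcal S$ for typical pairs. Hence $\mathbb E\,\mathcal G=\mathcal T\Xi$ up to a negligible error.

Under $\nu^X$, outside a negligible event, $\sum_U\eta=n_U$ forces $|X-x^*|\le K_2^{2/3}$, and (4.6) holds with $X_0=X$. Then exactly one $A_y$ occurs, and $X\in I_y$. Thus, up to negligible errors, $\Xi=\sum_y\mathbf 1_{A_y}\Xi$ and
$$\mathbf 1_{A_y}\Xi=\mathbf 1_{A_y}\Delta\sum_{X\in I_y}\nu^X\Big(\,\cdot\ ;\ \sum_U\eta=n_U\Big).$$
The right side is invariant under $\mathcal T_y$. So $\mathcal T\Xi=\Xi$ up to a negligible error. ∎

### 4.4. Proof of Theorem 4.2

Fix a neighborhood of $\mathcal E_\tau g$ and a large constant $M$. Let $Z(\tau N,h)$ be $1$ if the rescaling of $h$ lies in this neighborhood, and $e^{-MN}$ otherwise. Define
$$Z(t,h)=\mathbb E[Z(\tau N,h_{\tau N})\mid h_t=h],\qquad F=\log Z.$$
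Then $\partial_tF=-\sum_xc_x(e^{\nabla_xF}-1)$. We must bound $F$ from below at the given initial state.

We first claim that
$$|\nabla_xF(t,h)|\le C\log N\qquad\text{for }t\le t_1:=\tau N-1/N. \tag{4.7}$$
Indeed, $Z(t,h)$ is an average of numbers in $[e^{-MN},1]$ over the number of remaining rings, which is Poisson with mean $N(\tau N-t)$. More than $N^2$ rings have probability $e^{-cN^2}$. Differentiating the Poisson weights gives $-\partial_tF\le2N^2/(\tau N-t)$. So $c_xe^{\nabla_xF}\le3N^3$. Applying this to an exchange and to its inverse, and using (A1), proves (4.7).

Set $\Phi(t)=\mathbb E[\mathcal GF(t,\cdot)]$, with the kernel evaluated at $(h^1_t,h^2_t)$. Then $\Phi(0)$ is the value we seek. At time $t_1$, the rescaled glued height is within $C(\varepsilon+\delta)+o(1)$ of $\mathcal E_\tau g$. With probability $e^{-1}$ no clock rings after $t_1$, so $\Phi(t_1)\ge-1$. It therefore suffices to prove
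$$\int_0^{t_1}\Phi'(t)\,dt\le N\big(\tau\kappa'+C\varepsilon'+C_\varepsil\delta+o(1)\big), \tag{4.8}$$
where $C_\varepsil$ denotes a constant depending on $\varepsilon$, written $C_\varepsilon$ below. By Dynkin's formula,
$$\Phi'=\sum_x\mathbb E\Big[\sum_{i=1,2}\tilde c^{\,i}_x\nabla^i_x\mathcal GF-\mathcal G\big(c_x(e^{\nabla_xF}-1)\big)\Big], \tag{4.9}$$
where $\nabla_x^i$ acts on $h^i$.

We will repeatedly use the independent shift $n$. Given the unshifted processes, $h^1(x)-h^2(x)$ takes any one value with probability at most $C/(\delta N)$.

*Step 1: changes of the block parameters.* An exchange at the end of a block changes a block density by $1/K_3$. It switches the block on or off with $\theta$-probability at most $C_\varepsilon/K_3$. It changes each $\mathcal T_y$ by at most $CK/K_3$ in total variation.

Averaged over $n$, a block has at most $CK_3/(\delta N)$ points satisfying condition 2. By (4.7), resampling a window changes $F$ by at most $K^3$. The expected number of such exchanges is $O(N^2/K_3+N^{3/2})$. Their effect through the parameters is thus $O_{\varepsilon,\delta}(K^4N/K_3)=o(N)$.

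From now on, $\nabla_x^i$ leaves the parameters of all blocks fixed. Put
$$Y_x=\sum_ic_x^i\nabla_x^i\mathcal GF-\mathcal G(c_x\nabla_xF).$$
An exchange affects the kernel only within distance $O(K)$. So $\nabla_x^i\mathcal GF$ and $Y_x$ are $O(K^2\log N)$, hence at most $K^3$ in size.

If $|h^1(x)-h^2(x)|>40K$, the glued height near $x$ is simply the lower of the two. A move of the lower one is copied, and a move of the upper one has no effect. In that case $Y_x=0$.

*Step 2: the cost of the conditionings.* Call a block *near* if $|h^1-h^2|\le3K_3$ at its left end. For a bond which is not in a near block, the last paragraph and (2.1) bound the summand in (4.9) by $\sum_i\int\mathcal H(\lambda_x^i)\,dy$. These bonds contribute at most $N\tau\kappa'+o(N)$, by Lemma 4.3.

In near blocks, replace $\tilde c^{\,i}_x$ by $c_x^i$. Averaging over $n$ first, the error is $O_\delta(K^3\cdot K_3N^{-1}\cdot N^{3/2})=o(N)$. The summand becomes
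$$Y_x-\mathcal G\big(c_x(e^{\nabla_xF}-1-\nabla_xF)\big). \tag{4.10}$$

*Step 3: near blocks which are off.* Here the glued height is $\min(h^1,h^2)$. If $|h^1(x)-h^2(x)|>R+2$, then (4.10) is nonpositive.

Otherwise, a move of either process at $x$ either leaves the minimum unchanged or performs the exchange at $x$ on it. So (4.10) is an average of terms $c'y-c_x(e^y-1)$, with $y=\nabla_xF$ and $0\le c'\le2$. By (A1), these are at most $C$.

The total contribution is at most $CN/\delta$ times the expected area of the part of $\mathcal Z$ covered by blocks which are off. Since $K_3\gg\ell$, Proposition 3.1 shows that this area is $o(1)$ outside the fan. By (4.5), the contribution is at most $N(C_\varepsilon\delta+o(1))$.

*Step 4: near blocks which are on.* Let $\Gamma(y)=c_0(\sqrt{1+y^2}-1)$, with $c_0>0$ small. By (A1), (4.10) is at most $Y_x-\mathcal G\Gamma(\nabla_xF)$. This expression is bounded by $2K^3$ in size.

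For each block, replace the laws of both processes by their symmetrizations in that block. This does not change whether the block is near or on. Lemma 2.3 applies to the heights themselves, since they range over an interval of length $O(N)$. After averaging over $n$, the total error is $O_\delta(K^3K_3^3N^{1/2})=o(N)$.

Divide the block into *cells* $U$ of $K_2$ sites. Discard the cells within $K_3^{1/2}$ of the ends of the block, and the bonds within $2R+2$ of the ends of a cell. The discarded bonds form a fraction $O(1/K_2)$ of all bonds. Since $Y_x=0$ unless $|h^1-h^2|\le40K$, they contribute $O_\delta(K^4N/K_2)=o(N)$.

For a remaining cell $U=(x_L,x_R]$, let $Y_U$ be the sum of $Y_x-\mathcal G\Gamma(\nabla_xF)$ over its remaining bonds $x_1\le x<x_2$. Let $\mathcal F$ be generated by:

- $n$ and $\theta$;
- both height functions outside the block and at its ends;
- within the block, $h^+$ up to $x_L$ and $h^-$ from $x_R$ on.

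Then $x^*$ is $\mathcal F$-measurable. We claim that, outside a negligible event and up to a negligible error,
$$\mathbb E[Y_U\mid\mathcal F]\le\begin{cases}C\varepsilon'+o(1),&x^*\text{ central},\\ C_\varepsilon K^4,&x^*\text{ within }K_2^{3/4}\text{ of an end of }U,\\0,&\text{otherwise}.\end{cases} \tag{4.11}$$

For typical pairs, at most $C_\varepsilon K$ sites of the block have $|h^1-h^2|\le40K$. In the third case, none of them is in $U$. This proves the last two cases.

Suppose that $x^*$ is central. For typical pairs, the glued height in the block is $h^+$ to the left of $U$ and $h^-$ to the right. Let $F_U$ be $F$ averaged over the resamplings in other blocks, regarded as a function of the configuration in $U$ with $n_U$ particles. It is $\mathcal F$-measurable. After subtracting a constant, $|F_U|\le K_2^3$ by (4.7).

Since $\Gamma$ is convex, replacing $F$ by $F_U$ only increases $Y_U$. Set $\mathcal GF_U=0$ for pairs which are far from typical on $U$. We are left with a function of $\eta^\pm|_U$ of size $O(K_2^4)$.

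Given $\mathcal F$, the two configurations on $U$ are independent samples without replacement from at least $K_3^{1/2}$ sites. Outside a negligible event, the sampled densities are within $K_3^{-1/5}$ of $\rho^\pm$. Their joint law is then within $O(K_2K_3^{-1/5})=o(K_2^{-4})$ of $\nu_{\rho^+}\otimes\nu_{\rho^-}$. So we may use this product law.

By (A2),
$$\mathbb E\sum_{x=x_1}^{x_2-1}c_x^\pm\nabla_x^\pm\mathcal GF_U=\mathbb E\big[(\sigma_{x_2}G-\sigma_{x_1}G)(\eta^\pm)\,\mathcal GF_U\big].$$
For typical pairs, the glued configuration equals $\eta^+$ near $x_1$ and $\eta^-$ near $x_2$. It does not depend on $\eta^+$ near $x_2$ or on $\eta^-$ near $x_1$. We may therefore replace $G$ at these last two places by $\hat G(\rho^+)$ and $\hat G(\rho^-)$, with a negligible error.

Extend $F_U$ by zero to the other particle numbers. Lemma 4.5 and (4.3) give
$$\mathbb E[Y_U\mid\mathcal F]\le\Delta\sum_X\nu^X\Big[\zeta_XF_U-\sum_x\Gamma(\nabla_xF_U)\Big]+o(1).$$
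Terms with $|X-x^*|>K_2^{2/3}$ are negligible.

Now apply Lemma 4.4, translated to each $X$. The terms containing $J$ telescope, leaving negligible boundary terms. For the rest, use
$$\varphi y-\Gamma(y)\le\varphi^2/c_0\qquad(|\varphi|\le c_0).$$
The gradients of $F_U$ vanish off $\{\sum_U\eta=n_U\}$, and $\Xi$ has mass $1+o(1)$. The result is at most $\varepsilon'/c_0+o(1)$, which proves (4.11).

Finally, we average over $n$. Changing $n$ by one moves $x^*$ by $1/\Delta$. So at most $2\varepsilon K_2$ values of $n$ give the first case in (4.11), and $O(K_2^{3/4})$ values give the second. Both cases require the cell to lie in $N\mathcal Z$. Since $K^4K_2^{3/4}=o(K_2)$, the total contribution is at most
$$\frac{|\mathcal Z|N^2}{K_2}\cdot\frac{C\varepsilon\varepsilon'K_2+o(K_2)}{\delta N}\le N\big(C\varepsilon'+C_\varepsilon\delta+o(1)\big),$$
by (4.5). This proves (4.8).

Take $M>\tau\kappa(v,m)+1$. The probability of ending in the chosen neighborhood is at least $e^{\Phi(0)}-e^{-MN}$. Let $\delta\to0$, then $\varepsilon\to0$, then $\varepsilon'\to0$. Since $\kappa'\to\kappa(v,m)$, Theorem 4.2 follows. ∎

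## 5. From gluing to the lower bound

Theorem 4.2 sustains antishocks which are already present. To create them, we block bonds for a short time.

**Lemma 5.1.** *For any profile $g$ and any points $x_1,\dots,x_n$, the profile*
$$g'=\min\Big(S_\delta g,\ \min_i\big[g(x_i)+(\cdot-x_i)_+\big]\Big)$$
*satisfies $\mathcal C_\delta(g,g')\le n\delta$.*

*Proof.* We may assume the points are distinct modulo 1. Forbid all rings at the bonds $\lfloor Nx_i\rfloor$ until time $\delta N$. This event has probability $e^{-n\delta N}$. Along any subsequence, Lemma 2.2 gives a conditioning with some limit $h$.

Its cost measure has mass $n\delta+o(1)$. Since $\mathcal H(0)=1$, the blocked bonds account for mass $n\delta$. By Proposition 3.1, $\Pi_h\le0$ off the walls $x=x_i$. Also $h$ is constant on each wall, so $h(\delta)\le g'$ by (1.1).

By Lemma 3.3(b), calibrated segments can be continued backward from $(\delta,x)$ until they reach a wall or time zero. Since $\mathcal L(t,y)\ge y_+$, this gives $h(\delta)\ge g'$. ∎

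**Proposition 5.2.** *Consider an elementary step on $[0,\tau]$ whose points $x_1,\dots,x_n$ and their translates are more than $4V\tau$ apart. Put $\gamma_i(t)=x_i+v_it$ and $y_i(t)=g(x_i)+m_it$. Suppose that $S_tg(\gamma_i(t))\ne y_i(t)$ for almost every $t$ and every $i$. Then for $0\le t<t'\le\tau$,*
$$\mathcal C_{t'-t}(\mathcal E_tg,\mathcal E_{t'}g)\le(t'-t)\sum_i\kappa(v_i,m_i).$$

*Proof.* By (4.2) and the semigroup property of $S$,
$$\mathcal E_{t'}g=\min\Big(S_{t'-t}\mathcal E_tg,\ \min_i\big[y_i(t)+w_{v_i,m_i}(t'-t,\cdot-\gamma_i(t))\big]\Big). \tag{5.1}$$

We first prove the crude bound $n(t'-t)$. Divide $[t,t']$ at times $t_k$ with mesh $\delta$, and start from $g_0=\mathcal E_tg$. Obtain $g_{k+1}$ from $g_k$ by Lemma 5.1, with walls at those $\gamma_i(t_k)$ for which $g_k(\gamma_i(t_k))\ge y_i(t_k)$.

Each wall term is at least $\mathcal E_{t_k}g$. By induction, $g_k\ge\mathcal E_{t_k}g-C\delta$ with $C$ independent of $k$.

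A step with a wall increases the height along $\gamma_i$ by at most $(v_i)_+\delta\le m_i\delta$. So $g_k(\gamma_i(t_k))\le y_i(t_k)+C\delta$ for all $k$. Since $g_{k+l}\le S_{l\delta}g_k$, (4.2) and (5.1) show that the last profile is at most $\mathcal E_{t'}g+C\delta$. Letting $\delta\to0$ proves the crude bound.

Say that $i$ is *present* at time $t$ if $y_i(t)<S_tg(\gamma_i(t))$, and *absent* if the reverse strict inequality holds. The times at which some $i$ is neither form a closed null set. Cover this set by finitely many intervals of small total length, and use the crude bound on them.

What remains is a finite union of compact intervals, on each of which every $i$ keeps its status. If $i$ is present, $\mathcal E_tg$ is exactly a translate of $W_{a_i,b_i}(0,\cdot)$ in a uniform neighborhood of $\gamma_i(t)$. If $i$ is absent, its term in (5.1) can be dropped for all small $t'-t$. So each remaining interval splits into finitely many steps covered by Theorem 4.2, or by Corollary 3.4 if no $i$ is present. ∎

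It remains to approximate a general path by elementary steps. We use a finite network of curves, an idea which also underlies the large deviations of the directed landscape in [DDV]. The following is proved in the Appendix.

**Proposition 5.3.** *Let $I(h)<\infty$ and $0<t_0<T$. For every $x_0$, there is a Lipschitz curve $\gamma$ on $[0,t_0]$, with $\gamma(t_0)=x_0$ and $\gamma'\in\mathcal V$, such that for every interval $J\subset(0,t_0]$,*
$$\int_J\kappa\Big(\gamma'(t),\frac d{dt}h(t,\gamma(t))\Big)dt\le\Pi_h^+\big(\{(t,\gamma(t)):t\in J\}\big).$$

*Proof of Theorem 1.1: lower bound.* Let $I(h)<\infty$. Choose an $\varepsilon$-net $z_1,\dots,z_n$ of $(0,T)\times\mathbb R/\mathbb Z$. From each $z_i$ in turn, follow the curve of Proposition 5.3 backward, until it meets an earlier arc or reaches time zero. Remove an initial piece of duration $\delta$ from each arc. The remaining compact arcs are disjoint.

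Divide $[0,T]$ into steps of small length $\tau$. For each arc spanning a step, let $x_i$ be its starting point, $v_i$ its mean speed, and $\bar m_i$ the mean rate of increase of $h$ along it. By Jensen's inequality and Proposition 5.3,
$$\sum_{\text{steps}}\sum_i\tau\kappa(v_i,\bar m_i)\le I(h). \tag{5.2}$$
In particular $\bar m_i\ge(v_i)_+$.

Define $h_\tau$ by successive elementary steps from $h_0$. In each step choose $m_i\in(\bar m_i,\bar m_i+\tau)$ so that the null set condition of Proposition 5.2 holds. This excludes only countably many values. Omit the indices with $m_i\ge f^*(v_i)$; for them the bounds below follow from (1.1). For small $\tau$, the points are sufficiently separated.

By Proposition 5.2, (5.2) and (2.2), every neighborhood of $h_\tau$ has probability at least $e^{-NI(h)-o(N)}$. We finish by comparing $h_\tau$ with $h$.

Let $\epsilon_i$ be the largest deviation of $h$ from its linear interpolation along the $i$th chord in a given step. By (1.1) and (4.2), during that step
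$$h\le h(\text{start of the chord})+w_{v_i,m_i}+\epsilon_i,$$
with $w_{v_i,m_i}$ centered at the start of the chord. So $\sup(h-h_\tau)$ is at most the sum of all the $\epsilon_i$. This sum tends to zero with $\tau$, because the step averages of $\gamma'$ and of $\frac d{dt}h(t,\gamma(t))$ converge to these functions in $L^1$.

Conversely, $h_\tau-h$ increases by at most $\tau^2$ along each chord. Following the arcs from $z_i$ back to time zero gives $(h_\tau-h)(z_i)\le Cn(\delta+\tau)$. Both functions are uniformly Lipschitz. Thus $\|h_\tau-h\|\le C\varepsilon$ when $\delta$ and then $\tau$ are small. ∎

*Proof of Corollary 1.2.* Take a ring of $N=\lfloor t/T\rfloor$ sites, with $h_0(x)=x_+$ on $[-\frac12,\frac12]$. By counting chains of rings as in Section 3, the ring and the line give the same $N_{\lfloor vt\rfloor}(t)$ except with probability $e^{-Mt}$. Here $M$ is as large as we wish when $T$ is small.

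Proposition 5.2, applied with one point and any $m'\in(v_+,m)$, gives the lower bound $-\kappa(v,m')$. Let $m'\uparrow m$.

For the upper bound, use Theorem 1.1 on a slightly longer time interval. Suppose $I(h)<\infty$ and $h(T,vT)\le mT$. Follow the curve of Proposition 5.3 from $(T,vT)$ to $(0,yT)$. By Jensen's inequality,
$$I(h)\ge T\kappa(v-y,\,m-y_+)\ge T\kappa(v,m),$$
where the last step uses $y_+\ge\rho y$ for $\rho\in[0,1]$.

The formula for the moments follows by integrating the tail, since $N_x(t)\ge x_+$. ∎

## Appendix: Backward characteristics

We prove Proposition 5.3. Let $\gamma$ be a Lipschitz curve with speeds in $\mathcal V$. Write $v(t)=\gamma'(t)$ and $m(t)=\frac d{dt}h(t,\gamma(t))$. Restrict $\Pi_h$ to the graph of $\gamma$ and project it to the time axis. Let $\pi(t)$ be the density of the absolutely continuous part of this measure.

**Lemma A.1.** *For almost every $t$ with $\pi(t)>0$, we have $\pi(t)=\kappa(v(t),m(t))$.*

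*Proof.* For almost every $t$, the derivatives $v,m$ exist and $t$ is a Lebesgue point of the projected measure. For almost every $t$ we also have that the mass of $|\Pi_h|$ off the graph, in a ball of radius $r$ around $(t,\gamma(t))$, is $o(r)$ [AFP, Theorem 2.56].

Blow up at such a point. By Lemma 3.3(a), a subsequence converges to a weak solution $H$ on $\mathbb R^2$. It satisfies $H(t,vt)=mt$, and $\Pi_H$ is $\pi\,dt$ on the line $x=vt$ and zero elsewhere.

Apply Lemma 3.3(b) to $H$ and to $-H(-t,-x)$. Every point off the line has both a backward and a forward calibrated segment. By (1.1) and the strict convexity of $f^*$ on $\mathcal V$, the two have the same speed $v'$. They therefore extend to a calibrated line, which continues until it meets $x=vt$.

At its interior points, (1.1) traps $H$ between two tangent $C^1$ functions. So $H$ is differentiable there, with $\partial_xH=\rho$ and $f'(\rho)=v'$. We claim that
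$$\rho v-f(\rho)=m. \tag{A.1}$$

If $v'=v$, the two lines are parallel. Since $H$ is Lipschitz, it grows at the same rate on both, which gives (A.1). Suppose instead that the calibrated line through $(t,x)$ meets $x=vt$ at a time $t_1<t$. By (1.1), the function
$$t'\mapsto mt'+\mathcal L(t-t',x-vt')$$
is minimal at $t_1$. Its derivative there is $m+f(\rho)-\rho v$, which gives (A.1). The case $t_1>t$ is symmetric.

Equation (A.1) has at most two roots. By Darboux's theorem, $\partial_xH$ is constant on each horizontal half-line on either side. The calibrated segments show that this constant does not depend on time. Call the values $a$ on the left and $b$ on the right.

Then $\pi$ is given by the integral in (4.1). It is positive only if $a<b$, and in that case it equals $\kappa(v,m)$. ∎

*Proof of Proposition 5.3.* For $0<r\le t$, let
$$\mathcal D(t,x,r)=S_rh(t-r)(x)-h(t,x)\in[0,Cr],$$
and let $\mathcal R$ be the rectangle $(t-r,t)\times(x-2Vr,x+2Vr)$.

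By scaling, compactness and Lemma 3.3, for each $\varepsilon>0$ there is $\delta>0$ such that $\Pi_h^+(\mathcal R)\le\delta r$ implies $\mathcal D\le\varepsilon r$. Consequently,
$$\mathcal D(t,x,r)\le\varepsilon r+C_\varepsilon\Pi_h^+(\mathcal R). \tag{A.2}$$

Take $r=t_0/k$. Starting from $(t_0,x_0)$, move repeatedly to a minimizer in the Hopf–Lax formula with time step $r$ and speed in $\mathcal V$. As $k\to\infty$, a subsequence of these polygonal curves converges uniformly to a curve $\gamma$.

Sum (A.2) over the steps meeting an interval $[t',t'']\subset(0,t_0)$. The rectangles are disjoint, and they shrink to the graph of $\gamma$. The integral of $f^*$ of the speed is lower semicontinuous. Hence
$$\int_{t'}^{t''}\big(f^*(v)-m\big)\,dt\le\varepsilon(t''-t')+C_\varepsilon\Pi_h^+\big(\{(t,\gamma(t)):t'\le t\le t''\}\big).$$
Differentiating gives $f^*(v)-m\le\varepsilon+C_\varepsilon\pi_+$ almost everywhere, for every $\varepsilon>0$.

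Thus $\kappa(v,m)=0$ almost everywhere on $\{\pi\le0\}$. On $\{\pi>0\}$, Lemma A.1 gives $\kappa(v,m)=\pi$. Integration over $J$ completes the proof. ∎
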